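\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Cyl}{\operatorname{Cyl}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\coker}{\operatorname{coker}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Lines generate the one-cycles]{Lines generate the one-cycles of a Fano complete intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\PP^n$ be a closed subscheme over an algebraically closed field, defined by $c\le n-2$ equations whose degrees add up to at most $n$. We prove that the integral Chow group $\CH_1(X)$ is generated by lines. This settles the case of index one, left open by Tian and Zong, and removes their hypotheses of smoothness and separable rational connectedness. We also prove that $\CH_1(X)$ is torsion free if $c\le n-4$, and that $\CH_1(X)=\ZZ$ for every hypersurface of degree $d$ with $4n\ge d^2+3d+4$.
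\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

The 27 lines of a smooth cubic surface generate its Picard group. In 1972, Clemens and Griffiths \cite{CG} showed that the lines of a cubic threefold generate its intermediate Jacobian, and in 1979 Bloch and Murre \cite{BM} studied the one-cycles on Fano threefolds of index one. These results lead one to ask whether every curve on a Fano complete intersection $X\subset\PP^n$ is rationally equivalent to an integral combination of lines. If $X$ has multidegree $(d_1,\dots,d_c)$, then its \emph{index} is $\iota=n+1-\sum d_i$, and the Fano condition is $\iota\ge1$.

Much is known with rational coefficients. Lewis \cite{Le} studied the cylinder map on the Chow groups of general hypersurfaces. Paranjape \cite{Pa}, Koll\'ar \cite[V.4]{Ko}, Esnault, Levine and Viehweg \cite{ELV}, and Otwinowska \cite{Ot} proved that $\CH_1(X)\otimes\QQ=\QQ$ when the degrees are small enough. Arguments of this kind pass to finite covers of the given curve, so they describe only a multiple of its class.

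The integral question was answered by Shen \cite{Sh} for smooth cubics. In 2014, Tian and Zong \cite[Theorem 6.1]{TZ} answered it under three assumptions: $X$ is smooth, $X$ is separably rationally connected, and $\iota\ge2$. Minoccheri and Pan \cite{MP} treated certain weighted complete intersections of large index. In \cite{TZ}, the first two assumptions supply the very free curves needed to deform an arbitrary curve. The third one is used twice, to connect $X$ by chains of lines and to break rational curves. It excludes the quartic threefold, the quintic fourfold, and every hypersurface of degree $n$ in $\PP^n$. The lines on a general such hypersurface sweep out only a divisor.

Our main result is that none of the three assumptions is needed. \emph{Let $X\subset\PP^n$ be any closed subscheme, over an algebraically closed field, defined by $c\le n-2$ equations of degrees $d_i$ with
$$
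d_1+\dots+d_c\le n.
$$
Then $\CH_1(X)$ is generated by lines} (Theorem \ref{main}). The scheme $X$ may be singular, reducible, or of excess dimension. Neither inequality can be relaxed.

We draw two consequences. If $c\le n-4$, then $\CH_1(X)$ is the direct sum of $\ZZ$ and a $\QQ$-vector space, and it equals $\ZZ$ over $\overline{\mathbb F}_p$ (Theorem \ref{torsion}). For smooth complex $X$ of index at least two, this could also be deduced from \cite{TZ} by the method of Bloch and Srinivas \cite{BS}. Next, $\CH_1(X)=\ZZ$ for every hypersurface of degree $d$ with $4n\ge d^2+3d+4$ (Theorem \ref{hyper}). The bound obtained in \cite{TZ}, for smooth separably rationally connected hypersurfaces, is $2n\ge d^2+d$. Ours is optimal for $d=2,3,4$. For $d\ge5$ it does not reach the conjectured range $n\ge2d$, which we leave open.

We work with spaces of quasi-maps, that is, of tuples of sections of a line bundle on a curve which satisfy the equations of $X$ and may have common zeros. Tian and Zong use these spaces in genus zero. In any genus, the count of equations in Tsen's theorem shows that they are connected once the line bundle has large degree. This reduces the problem to rational curves, with no deformation theory.

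To break a rational curve of degree $e$, Tian and Zong remove the constant quasi-maps and apply Hartshorne's connectedness theorem. This requires $e(\iota-1)>1$. We use the topology of $\PGL_2$ instead. A connected family of maps $\PP^1\to X$ which never breaks is a $\PGL_2$-bundle over a proper base, so it has nonzero compactly supported cohomology in degree three. We show by the Lefschetz theorem that this cohomology vanishes for all $e\ge2$. For conics, a splitting result had been obtained by Zong \cite{Zo}.

Thus lines generate modulo algebraic equivalence. To pass to rational equivalence, we combine the divisibility of algebraically trivial cycles with a relation that has a bounded coefficient. This reduction appears in \cite{TZ}, where it is attributed to Voisin. Our relation comes from osculating lines, a device that goes back to Roitman \cite{R1}; compare \cite{BM}, \cite{Le}.

The paper is arranged as follows.

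In Section 1 we introduce the quasi-maps and reduce to rational curves.

In Section 2 we compute the cohomology of the spaces of maps $\PP^1\to X$ in low degrees and split rational curves into lines.

In Section 3 we establish the relation given by osculating lines and prove the main theorem.

In Section 4 we show that there is no torsion, and in Section 5 we treat hypersurfaces of small degree.

\section{Quasi-maps and rational curves on $X$}

\subsection{Notation}
\begin{itemize}
\item $k$, an algebraically closed field. Points are closed points.
\item $X\subset\PP^n$, the subscheme defined by forms $f_1,\dots,f_c$ of positive degrees $d_1,\dots,d_c$, where $c\ge1$.
\item $\delta=n-c$ and $\iota=n+1-\sum d_i$. \emph{We always assume that $\delta\ge2$ and $\iota\ge1$.}
\item $F$, the Fano scheme of lines on $X$.
\item $\Cyl:\CH_0(F)\to\CH_1(X)$, the map sending a point to the class of its line.
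\item $A\subset\CH_1(X)$, the subgroup of algebraically trivial classes.
\item $\Lambda=\ZZ/m$, where $m$ is a fixed prime invertible in $k$.
\item $H^j$ and $H^j_c$, \'etale cohomology and compactly supported \'etale cohomology with coefficients in $\Lambda$.
\end{itemize}
A rational curve is an integral curve with normalization $\PP^1$. The group $A$ is generated by images of Jacobians of curves, hence it is divisible.

\subsection{Spaces of quasi-maps}
We need the following standard form of the Lefschetz theorem. It makes no assumption on the zero set.

\begin{lemma}\label{lef}
Let $Z\subset\PP^N$ be the zero set of $r$ forms. Then $H^j(\PP^N)\to H^j(Z)$ is bijective for $j<N-r$ and injective for $j=N-r$.
\end{lemma}

\begin{proof}
The complement $U$ of $Z$ is a union of $r$ affine open sets. By Artin's vanishing theorem and the Mayer--Vietoris spectral sequence, $H^j(U)=0$ for $j\ge N+r$. As $U$ is smooth of dimension $N$, Poincar\'e duality gives $H^j_c(U)=0$ for $j\le N-r$.
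\end{proof}

Let $C$ be a smooth connected projective curve of genus $g$, and let $M$ be a line bundle on $C$ of degree $e\ge\max(0,2g-1)$. Define
$$
Q(C,M)\subset\PP\bigl(H^0(C,M)^{\oplus(n+1)}\bigr)
$$
as the scheme of nonzero tuples $u=(u_0,\dots,u_n)$, up to a scalar, such that $f_i(u)=0$ in $H^0(C,M^{\otimes d_i})$ for all $i$. After its common zeros are removed, $u$ defines a morphism $\varphi_u:C\to X$. By Riemann--Roch, the dimension of the ambient space exceeds the number of equations by
\begin{equation}\label{count}
\begin{split}
(n+1)(e+1-g)-1&-\sum_i(d_ie+1-g)\\
&=\iota e+(\delta+1)(1-g)-1.
\end{split}
\end{equation}

\begin{proposition}\label{rational}
Every one-cycle on $X$ is algebraically equivalent to an integral combination of rational curves.
\end{proposition}

\begin{proof}
Let $\varphi:C\to X$ be the normalization of an integral curve in $X$. Put $M=\varphi^*\OO(1)\otimes\OO_C(D)$, where $D$ is an effective divisor of large degree. Since $\iota\ge1$, the number (\ref{count}) is positive. So $Q=Q(C,M)$ is connected by Lemma \ref{lef}.

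There is a point $u\in Q$ with $\varphi_u=\varphi$. There is also a point $u'\in Q$ with $\varphi_{u'}$ constant: multiply the coordinates of a point of $X$ by a nonzero section of $M$. Join $u$ to $u'$ by a chain of curves in $Q$. It suffices to show that, for a morphism $t\mapsto u_t$ from a smooth connected projective curve $T$ to $Q$, the cycle $(\varphi_{u_t})_*[C]$ is independent of $t$ modulo algebraic equivalence and rational curves.

The tuples $u_t$ define a rational map $T\times C\dashrightarrow X$. As $u_t\ne0$, this map is defined and equal to $\varphi_{u_t}$ at the general point of every fiber $\{t\}\times C$. Resolve it by blowing up points, and let $S\to X$ be the resulting morphism. The fiber $S_t$ consists of the strict transform of $\{t\}\times C$, with multiplicity one, and of exceptional curves. Hence the image of $[S_t]$ is $(\varphi_{u_t})_*[C]$ plus a sum of rational curves. These images are algebraically equivalent to each other.
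\end{proof}

\section{Splitting rational curves into lines}

\subsection{Notation}
For $e\ge0$ we will use the following symbols.
\begin{itemize}
\item $Q_e=Q(\PP^1,\OO(e))$, so that $Q_0=X$.
\item $h\in H^2(Q_e)$, the hyperplane class.
\item $U_e\subset Q_e$, the open set of tuples with no common zero. It is the scheme of morphisms $\PP^1\to X$ of degree $e$.
\item $Q_e^i\subset Q_e$, the closed set where $\deg\varphi_u\le i$.
\item $G=\PGL_2$, acting on $U_e$ by reparametrization.
\end{itemize}
By Lemma \ref{lef} and (\ref{count}),
\begin{equation}\label{HQ}
H^j(Q_e)=
\begin{cases}
\Lambda h^{j/2}\simeq\Lambda&\text{for $j$ even},\\
0&\text{for $j$ odd},
\end{cases}
\qquad 0\le j<\iota e+\delta.
\end{equation}
Multiplication by binary forms of degree $e-i$ maps $Q_i\times\PP^{e-i}$ onto $Q_e^i$. It induces a proper bijection
\begin{equation}\label{strata}
U_i\times\PP^{e-i}\longrightarrow Q_e^i\smallsetminus Q_e^{i-1},
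\end{equation}
and hence an isomorphism on $H^*_c$. In particular, we may identify $Q_e^0$ with $X\times\PP^e$ when computing cohomology.

\subsection{Cohomology of the spaces of maps}

\begin{lemma}\label{low}
If $e\ge1$, then $H^j_c(U_e)=0$ for $j\le2$.
\end{lemma}

\begin{proof}
Send $u\in U_e$ to the resultant $\Res(\sum a_iu_i,\sum b_iu_i)$, a nonzero form in $(a,b)$. It is a power of the Chow form of the curve $\varphi_u(\PP^1)$. We obtain a morphism from $U_e$ to a projective space, each nonempty fiber of which consists of all the maps with a given image $\Gamma$.

Let $\nu:\PP^1\to\Gamma$ be the normalization and $r=e/\deg\Gamma$. Let $R_r\subset\PP^{2r+1}$ be the variety of self-maps of $\PP^1$ of degree $r$. The map $\gamma\mapsto\nu\circ\gamma$ is a bijection from $R_r$ onto the fiber. It is proper, because it extends to a morphism $\PP^{2r+1}\to Q_e$ under which the preimage of $U_e$ is $R_r$. Now $R_r$ is the complement of the resultant hypersurface, so it is smooth and affine of dimension $2r+1\ge3$. Thus $H^j_c$ vanishes on every fiber for $j\le2$, and the Leray spectral sequence gives the result.
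\end{proof}

\begin{proposition}\label{coh}
The following assertions hold:

(i) If $e\ge2$, then $H^3_c(U_e)=0$.

(ii) If $\delta\ge3$, then $H^3_c(U_1)\simeq\Lambda$.

(iii) If $\delta\ge4$, then $H^4_c(U_1)=0$.
\end{proposition}

\begin{proof}
(i) Put $D=Q_e^{e-1}=Q_e\smallsetminus U_e$. In the exact sequence
$$
H^2(Q_e)\to H^2(D)\to H^3_c(U_e)\to H^3(Q_e),
$$
the last term vanishes by (\ref{HQ}), since $\iota e+\delta\ge4$. We have to show that the first arrow is surjective.

By (\ref{strata}), Lemma \ref{low} and the K\"unneth formula, $H^2_c(D\smallsetminus Q^0_e)=0$. So $H^2(D)\to H^2(X\times\PP^e)$ is injective. Multiplication by a fixed nonzero binary form of degree $e-1$ embeds $Q_1$ linearly in $Q_e$. Its image lies in $D$, because $e\ge2$, and meets $X\times\PP^e$ in $X\times\PP^1$ for a line $\PP^1\subset\PP^e$. We get a commutative square of restriction maps
$$
\begin{array}{ccc}
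H^2(D)&\longrightarrow&H^2(X\times\PP^e)\\
\downarrow&&\downarrow\\
H^2(Q_1)&\longrightarrow&H^2(X\times\PP^1).
\end{array}
$$
The right arrow is bijective, both groups being $H^2(X)\oplus H^0(X)$. Hence the left arrow is injective. As $\iota+\delta\ge3$, the group $H^2(Q_1)$ is generated by $h$. Therefore $H^2(D)$ is generated by the restriction of $h$.

(ii) We have an exact sequence
$$
H^2(Q_1)\to H^2(X\times\PP^1)\to H^3_c(U_1)\to H^3(Q_1).
$$
By (\ref{HQ}) for $e=0,1$, the first term is $\Lambda h$, the second is $\Lambda^2$, and the last is zero. The restriction of $h$ is nonzero, so the third term is $\Lambda$.

(iii) Consider the continuation
$$
H^3(X\times\PP^1)\to H^4_c(U_1)\to H^4(Q_1)\to H^4(X\times\PP^1).
$$
By (\ref{HQ}), the first term is zero and the third is $\Lambda h^2$. By Lemma \ref{lef}, $H^4(\PP^n)\to H^4(X)$ is injective, so $h^2$ is nonzero on $X\times\{\mathrm{pt}\}$. Thus the last arrow is injective.
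\end{proof}

\subsection{Families which do not break}
Let $\overline{\mathcal M}_e$ be the stack of unpointed stable maps to $X$ of genus $0$ and degree $e$. It is proper in every characteristic \cite{AO}. The maps with irreducible source form the open substack $[U_e/G]$. A map which is birational onto its image has trivial stabilizer, as a group scheme.

\begin{lemma}\label{torsor}
Let $N\to S$ be a $G$-torsor over a proper algebraic space. Then $H^3_c(N)\simeq H^0(S)$, and $H^1(S)$ injects into $H^4_c(N)$.
\end{lemma}

\begin{proof}
The variety $G$ is the complement of a smooth quadric in $\PP^3$. Hence $H^j_c(G)=0$ for $j\le2$, and
$$
H^3_c(G)=\coker\bigl(H^2(\PP^3)\to H^2(\PP^1\times\PP^1)\bigr)\simeq\Lambda.
$$
Since $G$ is connected, the direct images with compact support of $\Lambda$ are constant sheaves on $S$. So the Leray spectral sequence has $E_2^{i,j}=0$ for $j\le2$ and $E_2^{i,3}=H^i(S)$. Both assertions follow.
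\end{proof}

\begin{proposition}\label{split}
Every rational curve on $X$ is algebraically equivalent to a sum of lines.
\end{proposition}

\begin{proof}
Let $\Gamma$ be a rational curve of degree $e\ge2$. By induction on $e$, it suffices to make $\Gamma$ algebraically equivalent to a sum of rational curves of smaller degree. Let $N$ be the connected component of $U_e$ containing a normalization of $\Gamma$. It is stable under $G$.

If some map in $N$ is not birational onto its image, then $\Gamma$ is algebraically equivalent to a multiple of that image, and we are done. Otherwise $S=[N/G]$ is an algebraic space, open in $\overline{\mathcal M}_e$. The group $H^3_c(N)$ is a direct summand of $H^3_c(U_e)$, so it vanishes by Proposition \ref{coh} (i). By Lemma \ref{torsor}, $S$ is not proper, and hence not closed in $\overline{\mathcal M}_e$.

As $S$ is closed in $[U_e/G]$, its closure contains a stable map with reducible source. The source is a tree with at least two ends, and by stability no end is contracted. So all its components have degree less than $e$. The cycle of this stable map is algebraically equivalent to $\Gamma$, because $S$ is connected.
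\end{proof}

For $e=1$, the scheme $U_1$ is a $G$-torsor over $F$. Lemma \ref{torsor} and Proposition \ref{coh} give the following statement, whose first part is also proved in \cite{DM}.

\begin{corollary}\label{fano}
If $\delta\ge3$, then $F$ is nonempty and connected. If $\delta\ge4$, then $H^1(F)=0$.
\end{corollary}

\section{Osculating lines and rational equivalence}

\subsection{Notation}
We use intersection with pseudo-divisors and localized top Chern classes \cite[Chapter 2 and \S14.1]{Fu}. Both are defined on arbitrary schemes.
\begin{itemize}
\item $X_i$, the pseudo-divisor on $\PP^n$ defined by $f_i$.
\item $\eta=X_1\cdots X_c\cdot[\PP^{c+1}]\in\CH_1(X)$, a class of degree $\prod d_i$.
\item $Y=\{(x,l)\mid x\in X,\ l\subset\PP^n\text{ a line through }x\}$.
\item $\rho:Y\to X$, the projection, a $\PP^{n-1}$-bundle.
\item $p:B\to Y$, the universal line, with evaluation map $q:B\to\PP^n$.
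\item $E\subset B$, the section of $p$ given by the point $x$, and $\tau$, its equation.
\item $\xi=c_1(\OO_B(-E)|_E)$, regarded as a class on $Y$.
\end{itemize}
Since $\CH_{c+1}(\PP^n)=\ZZ[\PP^{c+1}]$, we have
\begin{equation}\label{eta}
X_1\cdots X_c\cdot\gamma\in\ZZ\eta\subset\CH_1(X)
\end{equation}
for every $(c+1)$-cycle $\gamma$ on $\PP^n$. The fiber of $B$ over $x\in X$ is the blowup of $\PP^n$ at $x$, and $E$ cuts out its exceptional divisor. In particular, $\xi$ is the hyperplane class on the fibers of $\rho$.

\subsection{The relation}
The section $q^*f_i$ vanishes on $E$, so it induces a section of the vector bundle
$$
V_i=p_*\bigl(q^*\OO(d_i)(-E)\bigr)\big/p_*\bigl(q^*\OO(d_i)(-d_iE)\bigr)
$$
on $Y$. This bundle is filtered by the order of vanishing along $E$. On a fiber of $\rho$, the graded pieces are $\OO(1),\dots,\OO(d_i-1)$.

Let $W\subset Y$ be the zero scheme of the resulting section of $V=\bigoplus V_i$. It parametrizes the pairs $(x,l)$ such that every $f_i|_l$ vanishes at $x$ to order at least $d_i$. The localized top Chern class of $V$ defines a homomorphism
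$$
\alpha:\CH_1(X)\to\CH_c(W),\qquad
\alpha(z)=\xi^{\iota-1}\cap c^{\mathrm{loc}}_{\mathrm{top}}(V)\cap\rho^*z;
$$
indeed $n-\sum(d_i-1)-(\iota-1)=c$.

The line bundle $q^*\OO(d_i)(-d_iE)$ is trivial on the fibers of $p$. Hence on $p^{-1}(W)$ we can write
\begin{equation}\label{factor}
q^*f_i=\tau^{d_i}\,p^*g_i,
\end{equation}
where $g_i$ is a section of a line bundle on $W$. Let $G_i$ be the pseudo-divisor of $g_i$. The common zeros of the $g_i$ are the pairs $(x,l)$ with $l\subset X$. Pushing $G_1\cdots G_c\cdot\alpha(z)$ forward by $(x,l)\mapsto l$, we obtain a homomorphism
$$
\Psi:\CH_1(X)\to\CH_0(F).
$$

\begin{proposition}\label{relation}
Let $N_0=\prod d_i!$. For every $z\in\CH_1(X)$,
$$
N_0z+\Cyl(\Psi(z))\in\ZZ\eta.
$$
\end{proposition}

\begin{proof}
We may assume that $z=[C]$ for an integral curve $C$, and carry out the construction over $C$. Put
$$
\beta=q^*X_1\cdots q^*X_c\cdot p^*\alpha(z).
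$$
This is a one-cycle class on $q^{-1}(X)\cap p^{-1}(W)$. By the projection formula and (\ref{eta}), $q_*\beta\in\ZZ\eta$.

By (\ref{factor}), $q^*X_i=d_iE+p^*G_i$. Expanding the product gives
$$
\beta=p^*(G_1\cdots G_c\cdot\alpha(z))+\beta',
$$
where $\beta'$ is supported on $E$. The image of the first term under $q$ is $\Cyl(\Psi(z))$. On $E$ we have $q=\rho p$, so $q_*\beta'=a[C]$, where $a$ is the degree of $\beta'$ over $C$.

The first term lies over finitely many points of $C$, so $a$ is also the degree of $\beta$ over $C$. We compute it on the fiber of $B$ over a smooth point $x\in C$. There $\alpha(z)$ restricts to $\prod(d_i-1)!\cdot\xi^{n-c}$. On the blowup of $\PP^n$ at $x$ we have $c_1(q^*\OO(1))^c\cdot p^*\xi^{n-c}=1$. Therefore $a=\prod d_i\cdot\prod(d_i-1)!=N_0$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $k$ be an algebraically closed field. Let $X\subset\PP^n_k$ be a closed subscheme defined by $c\le n-2$ forms of positive degrees $d_i$, with $\sum d_i\le n$. Then $\CH_1(X)$ is generated by the classes of the lines contained in $X$.
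\end{theorem}

\begin{proof}
Let $K=\coker(\Cyl)$. By Propositions \ref{rational} and \ref{split}, $A$ surjects onto $K$, so $K$ is divisible. By Proposition \ref{relation}, $K=N_0K$ lies in the cyclic group generated by the image of $\eta$. A divisible subgroup of a cyclic group is zero.
\end{proof}

The smooth conic shows that one cannot allow $c=n-1$. The theorem also fails for $\sum d_i=n+1$. A general quartic surface contains no line. A very general complex quintic threefold contains finitely many lines, whereas its group of one-cycles is not finitely generated \cite{Cl}.

\section{Torsion}

We will use the following consequence of noetherian induction, here and in the next section.

\smallskip
$(*)$ \emph{If $Z'\to Z$ is a surjective morphism of projective schemes, then there is an integer $b$ such that every integral curve in $Z$ is the image of an integral curve in $Z'$ under a map of degree at most $b$.}

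\subsection{Zero-cycles on a singular scheme}
The scheme $F$ may be singular even if $X$ is smooth. So we need a variant of Roitman's theorem.

\begin{lemma}\label{roitman}
Let $Z$ be a connected projective scheme with $H^1(Z)=0$. Then $\CH_0(Z)$ is torsion free.
\end{lemma}

\begin{proof}
By a theorem of Suslin, in the form proved by Geisser \cite{Ge} for arbitrary schemes, the higher Chow group $\CH_0(Z,1;\Lambda)$ is dual to $H^1(Z)$. It surjects onto the kernel of multiplication by $m$ on $\CH_0(Z)$, so there is no $m$-torsion. The degree zero part of $\CH_0(Z)$ is divisible, and hence so is its torsion subgroup. It is therefore enough to bound the exponent of the torsion.

By \cite{dJ}, there are surjections $Z_0\to Z$ and $Z_1\to Z_0\times_ZZ_0$ with $Z_0,Z_1$ smooth and projective, possibly disconnected. Let $K$ be the cokernel of the difference of the two maps $\CH_0(Z_1)\to\CH_0(Z_0)$. Then $K$ is the group of zero-cycles on $Z$ modulo the rational equivalences coming from $Z_0$. By $(*)$, the kernel of the surjection $K\to\CH_0(Z)$ has finite exponent. So the $m$-primary torsion of $K$ has finite exponent, and it suffices to show that the torsion of $K$ is finite.

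Let $T_i\subset\CH_0(Z_i)$ be the Albanese kernel and $P_i=\CH_0(Z_i)/T_i$. The Albanese map is bijective on torsion \cite{R2}, \cite{Mi}, so $T_i$ is a $\QQ$-vector space. The group $P_i$ is an extension of a lattice by $\Alb(Z_i)(k)$. The snake lemma gives an exact sequence
$$
\ker(P_1\to P_0)\to\coker(T_1\to T_0)\to K\to\coker(P_1\to P_0)\to0.
$$
The first group is an extension of a finitely generated group by a divisible one, and the second is a $\QQ$-vector space. Hence the image of the second group in $K$ has the form $T/\Gamma$, with $T$ a $\QQ$-vector space and $\Gamma$ finitely generated. Its $m$-primary torsion has finite exponent, which forces $\Gamma=0$.

It follows that $K$ and $P=\coker(P_1\to P_0)$ have isomorphic torsion subgroups. The group $P$ is an extension of a finitely generated group by $J(k)/\Gamma'$, where $J$ is an abelian variety and $\Gamma'$ is finitely generated. The bound on $m$-primary torsion now forces $J=0$. Thus $P$ is finitely generated, and the torsion of $K$ is finite.
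\end{proof}

\subsection{The structure of the Chow group}

\begin{theorem}\label{torsion}
Let $X$ be as in Theorem \ref{main}.

(i) If $c\le n-3$, then $\CH_1(X)=\ZZ[l]\oplus A$ for any line $l\subset X$.

(ii) If $c\le n-4$, then $A$ is a $\QQ$-vector space. If moreover $k=\overline{\mathbb F}_p$, then $\CH_1(X)=\ZZ[l]$.
\end{theorem}

\begin{proof}
(i) By Corollary \ref{fano}, all the lines are algebraically equivalent. By Theorem \ref{main}, $A$ is then the kernel of the degree map.

(ii) Let $z\in A$ be a torsion class. By Corollary \ref{fano} and Lemma \ref{roitman}, $\CH_0(F)$ is torsion free, so $\Psi(z)=0$. Proposition \ref{relation} gives $N_0z\in\ZZ\eta$, and comparing degrees we get $N_0z=0$. So the torsion subgroup of $A$ is divisible and killed by $N_0$, hence zero. Being divisible and torsion free, $A$ is a $\QQ$-vector space. Over $\overline{\mathbb F}_p$ every point of a Jacobian is torsion, so $A=0$.
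\end{proof}

Part (ii) fails for $c=n-3$: on a smooth complex cubic threefold, $A$ is the intermediate Jacobian.

\section{Hypersurfaces of small degree}

We close with a range in which $A$ vanishes over every algebraically closed field. For smooth hypersurfaces and rational coefficients, the result and the use of osculating planes are due to Otwinowska \cite{Ot}; see also \cite{ELV}.

\begin{theorem}\label{hyper}
Let $X\subset\PP^n$ be any hypersurface of degree $d\ge2$, where $4n\ge d^2+3d+4$. Then $\CH_1(X)\simeq\ZZ$, generated by the class of any line.
\end{theorem}

\begin{proof}
The hypothesis implies $n\ge d+2$, so Theorem \ref{torsion} (i) applies. As $A$ is divisible, it suffices to show that it has finite exponent.

Let $f$ be the equation of $X$. Let $\Phi$ be the closed set of flags $x\in l\subset P$, with $P$ a plane in $\PP^n$, such that $f|_P$ is a scalar multiple, possibly zero, of the $d$-th power of an equation of $l$. For such a flag we have $l\subset X$ and
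\begin{equation}\label{special}
d[l]=X\cdot[P]=\eta,
\end{equation}
whether or not $P$ lies in $X$.

We claim that $\Phi\to X$ is surjective. Let $x\in X$, and let $X'\subset\PP^{n+1}$ be the hypersurface $w^d=f$. The lines on $X'$ through $(x:0)$ are parametrized by the zero set of forms of degrees $1,2,\dots,d$ in $\PP^n$. This set contains the zero set of forms of degrees $2,\dots,d$ in some $\PP^{n-1}$. By \cite[Th\'eor\`eme 2.1]{DM}, the latter contains a line provided that
$$
2(n-2)\ge\sum_{i=2}^d(i+1)\qquad\text{and}\qquad n\ge d+2.
$$
The first inequality is our hypothesis. So $X'$ contains a plane through $(x:0)$. It projects isomorphically onto a plane $P\subset\PP^n$ on which $f$ is the $d$-th power of a linear form vanishing at $x$. This proves the claim.

Let $C\subset X$ be an integral curve. By $(*)$, there are a smooth projective curve $C'$ and a morphism $C'\to\Phi$ which covers $C$ with degree $\nu\le b$, where $b$ does not depend on $C$. Let $\Sigma\to C'$ be the ruled surface formed by the lines $l$, let $\sigma$ be its section formed by the points $x$, and let $\epsilon:\Sigma\to X$ be the evaluation map. The classes $[\sigma]$ and $c_1(\epsilon^*\OO(1))$ differ by a combination of fibers. Hence
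$$
\nu[C]=c_1(\OO(1))\cap\epsilon_*[\Sigma]+\sum_j a_j[l_j],\qquad a_j\in\ZZ,
$$
where the lines $l_j$ satisfy (\ref{special}). Since $\epsilon_*[\Sigma]$ is supported on $X$, (\ref{eta}) gives
$$
d\,c_1(\OO(1))\cap\epsilon_*[\Sigma]=X\cdot\epsilon_*[\Sigma]\in\ZZ\eta.
$$
So $d\nu[C]\in\ZZ\eta$. Thus $d\cdot b!$ multiplies $\CH_1(X)$ into $\ZZ\eta$, and it kills $A$ for degree reasons.
\end{proof}

In particular, $\CH_1(X)=\ZZ$ for every quartic hypersurface of dimension at least seven. The bound cannot be lowered for $d=2,3,4$. For $d=2$ this is shown by the quadric surface. A smooth complex cubic fourfold has $h^{3,1}=1$, and a smooth complex quartic sixfold has $h^{5,1}=1$. Both have $\CH_0=\ZZ$, so neither can have $\CH_1=\ZZ$ \cite[\S10.3]{Vo}.

\end{document}
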